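\documentclass{amsart}
\usepackage{amssymb, mathrsfs, amsthm, amsmath}

\title[Canonical heights on pure Anderson modules]{The Lang--Silverman bound for pure Anderson modules, with polynomial dependence on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Disc}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Nc}{\mathscr{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

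\begin{abstract}
Let $\phi$ be a pure Anderson module, of any dimension, over an extension $L/\FF_q(T)$ of degree $d$. We prove that every $x\in\phi(L)$ with Zariski dense orbit satisfies
\[\hat h_\phi(x)\geq (2d)^{-\kappa}\,h(\phi/L),\]
where $h(\phi/L)\geq1$ is the least height of a model of $\phi$, and $\kappa$ depends only on $q$ and the numerical type of $\phi$. The same argument bounds the torsion submodule of $\phi(L)$ by a power of $2d$. In dimension one we obtain Ingram's height conjecture and Poonen's uniform boundedness conjecture for Drinfeld modules, both with constants polynomial in the degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $K=\FF_q(T)$, and let $L/K$ be an extension of degree $d$, not necessarily separable. An \emph{Anderson module} $\phi/L$ of dimension $g$ is an action $a\mapsto\phi_a$ of $\FF_q[T]$ on $\Ga^g$ by $\FF_q$-linear endomorphisms, such that the differential of $\phi_T$ is $T$ plus a nilpotent matrix. The \emph{pure} modules \cite{anderson} are the counterparts of abelian varieties, and those of dimension one are the Drinfeld modules. Denis \cite{denis} defined a canonical height $\hat h_\phi$ when the leading coefficient of $\phi_T$ is invertible. His construction extends to every pure module once we choose a \emph{weighting} (Definition~\ref{def:weighting}), which plays the part of a polarization. A weighted module has a \emph{type} $(g,r,b)$, where $r$ is the rank and $b$ bounds the weights; in Denis' setting $b=0$. We write $h(\phi/L)\geq 1$ for the least Weil height of the coefficients of $\phi_T$, taken over all $L$-rational coordinates compatible with the weighting.

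Our main result is the analogue of the Lang--Silverman conjecture for these objects. It places no condition on reduction, endomorphisms, or uniformizability.

\begin{theorem}\label{th:main}
For every $q$ and every type $(g,r,b)$ there is an effectively computable $\kappa$ with the following property. Let $[L:K]=d$, let $\phi/L$ be a weighted Anderson module of type $(g,r,b)$, and let $x\in\phi(L)$. Then either some non-zero additive polynomial of degree at most $(2d)^\kappa$ vanishes on $\{\phi_a(x):a\in\FF_q[T]\}$, or else
\[\hat h_\phi(x)\geq (2d)^{-\kappa}\,h(\phi/L).\]
In particular, the inequality holds whenever the orbit of $x$ is Zariski dense.
\end{theorem}

For a simple pure module one may take $b=r$, so that $\kappa$ depends only on $q$, $g$ and $r$. For torsion the weighting disappears altogether.

\begin{theorem}\label{th:torsion}
There is a $\kappa=\kappa(q,g,r)$ such that $\#\phi^{\mathrm{Tors}}(L)\leq(2[L:K])^\kappa$ for every finite extension $L/K$ and every pure Anderson module $\phi/L$ of dimension $g$ and rank $r$.
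\end{theorem}

Now let $A$ be the ring of functions on a curve over $\FF_q$ which are regular away from one point. Ingram \cite{ingram} attached to a Drinfeld $A$-module a $j$-invariant $j_\phi$ and a minimal discriminant $\Disc_{\phi/L}$. He bounded $\hat h_\phi$ from below in terms of these, with a constant depending on the number of places of bad reduction, and conjectured that for fixed $L$ this dependence can be removed. Poonen \cite{poonen} conjectured that $\#\phi^{\mathrm{Tors}}(L)$ is bounded in terms of $A$, the rank, and the degree of $L$. The case $g=1$ of our theorems contains both statements.

\begin{corollary}\label{cor:drinfeld}
For every $A$ and $r$ there is a $\kappa$ such that, for every Drinfeld $A$-module $\phi$ of rank $r$ and generic characteristic over an extension $L/\operatorname{Frac}(A)$ of degree $d$, we have $\#\phi^{\mathrm{Tors}}(L)\leq (2d)^\kappa$, and
\[\hat h_\phi(x)\geq(2d)^{-\kappa}\max\{1,h(j_\phi),\deg(\Disc_{\phi/L})\}\]
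for every non-torsion $x\in\phi(L)$.
\end{corollary}

Earlier uniform results for Drinfeld modules either depend on the places of bad reduction \cite{ghioca,ingram,ingramjulia}, or concern rank one \cite{poonen} or special cases in rank two \cite{armana,pal}. For abelian varieties over function fields of characteristic zero, the Lang--Silverman and uniform boundedness conjectures were proved by Looper and Yap \cite{looperyap}, following the approach of Hindry and Silverman \cite{hs} for elliptic curves. Gao and Gu \cite{gaogu} then gave explicit bounds, although those which depend only on the gonality are not polynomial in it. Both proofs use the Arakelov inequality and the theory of degenerations. Ours uses no reduction theory.

For a fixed module, Theorem~\ref{th:main} is a polynomial bound in Lehmer's problem. Such a bound was obtained for all Drinfeld modules by Bosser and Galateau \cite{bg}. Our $\kappa$ is large, and we do not prove Denis' conjecture \cite{denis} that the exponent $1$ is admissible. Nor do we treat modules which are not pure.

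The proof studies the heights of the spaces of vectors
\[\big(m(x),m(\phi_T(x)),\dots,m(\phi_T^{N-1}(x))\big),\]
as $m$ runs over the additive polynomials of degree at most $q^k$. If $x$ is very small, these heights grow at most polynomially in $k$. On the other hand, differentiating in the field $L$ shows that each step from $k$ to $k+1$ multiplies the height by $q$, up to a small error. So the initial heights are small, and this yields a small model of $\phi$. The error involves the ramification of $L$, and is controlled by a dichotomy: a conjugate of $(\phi,x)$ is either rarely congruent to $(\phi,x)$, or related to it by an isogeny of small degree, and ramification of the second kind costs almost nothing.

Several of the tools are classical. Combining a Kodaira--Spencer map with Frobenius pull-back goes back to Szpiro \cite{szpiro}, and filtering by Hasse derivatives is as in \cite{sv}. Lemma~\ref{lem:slope} is the slope inequality \cite{bost}, Lemma~\ref{lem:angle} refines an inequality found in \cite{struppeck}, and Lemma~\ref{lem:zero} is modelled on Shidlovskii's lemma. Frobenius congruences have been used in Lehmer's problem since Dobrowolski; see \cite{denis}. The filtration in Lemma~\ref{lem:weighting} is close to the abelian $\tau$-sheaves of \cite{bh}; see also \cite{cm}.

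Section~\ref{sec:prelims} fixes notation and collects facts about heights. In Section~\ref{sec:orbits} we attach power series to an orbit and prove the dichotomy, and in Section~\ref{sec:local} we use it to estimate derivatives at each place. Theorem~\ref{th:main} is proved in Section~\ref{sec:global}, and Theorem~\ref{th:torsion} and Corollary~\ref{cor:drinfeld} in Section~\ref{sec:torsion}.

\section{Notation and preliminaries}\label{sec:prelims}

Let $\Omega$ be an algebraic closure of $K$, of characteristic $p$. For a vector, matrix, subspace, or series in a variable $t$, the superscript $(i)$ means that all coefficients are raised to the power $q^i$. Elements of $\Aut(\Omega/K)$ also act on coefficients.

\subsection{Anderson modules}
The \emph{motive} of $\phi/L$ is the $L$-vector space $M$ of $\FF_q$-linear polynomials on $\Ga^g$, with the commuting operators $tm=m\circ\phi_T$ and $\tau m=m^q$. It is free of rank $g$ over the twisted polynomial ring $L\{\tau\}$, and a \emph{coordinate system} is a basis over this ring. We write $L\tau M$ for the $L$-span of $\tau M$. The quotient $M/L\tau M$ has dimension $g$, and $t-T$ is nilpotent on it.

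The module is \emph{pure of rank $r$} if $M$ is free of rank $r$ over $L[t]$, and $M\otimes L((t^{-1}))$ contains an $L[[t^{-1}]]$-lattice $\Lambda$ such that $\tau^\beta\Lambda$ spans $t^\alpha\Lambda$, for some $\alpha,\beta\geq1$. (If such a lattice exists over $\Omega$, then one exists over $L$: add up the images of any $L$-rational lattice under the powers of $t^{-\alpha}\tau^\beta$.) Determinants show that $\beta/\alpha=r/g$, and we set $s=r/g$. The module is \emph{simple} if $M$ has no proper non-zero $\tau$-stable saturated $L[t]$-submodule.

\begin{definition}\label{def:weighting}
A \emph{weighting of type $(g,r,b)$} is a function $\deg$ on $M\setminus\{0\}$ such that $\deg(tm)=\deg(m)+s$ for all $m$, and such that
\[\deg\Big(\sum c_{ij}X_j^{q^i}\Big)=\max\{i+w_j:c_{ij}\neq0\}\]
for some coordinate system $X_1,\dots,X_g$ and some weights $w_j\in\frac1g\ZZ\cap[0,b]$. Such coordinates are called \emph{compatible}. We write $M_k$ for the space of elements of degree at most $k$, and $\gr M$ for the associated graded space.
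\end{definition}

\begin{lemma}\label{lem:weighting}
Every pure module has a weighting, and a simple one has a weighting of type $(g,r,r)$. If $M'\subseteq M$ is a proper non-zero $\tau$-stable saturated $L[t]$-submodule, then $M'$ and $M/M'$ are motives of pure Anderson modules over $L$.
\end{lemma}

\begin{proof}
For $k\in\frac1g\ZZ$, let $\Lambda_k$ be the lattice spanned by the $t^n\tau^i\Lambda$ with $i\geq0$, $n\in\ZZ$ and $i+ns\leq k$. Then $t\Lambda_k=\Lambda_{k+s}$, and $\tau\Lambda_k$ spans $\Lambda_{k+1}$. The spaces $M_k=M\cap\Lambda_k$ are finite-dimensional, exhaust $M$, and vanish for $k$ very negative. Both $t$ and the linearization of $\tau$ are injective on $\gr M$. Hence $\gr M$ is free over $L\{\tau\}$ on homogeneous generators, and lifts of these form a basis of $M$. Shifting the index so that the least weight is $0$ gives a weighting.

If two consecutive weights differ by more than $s$, then the coordinates below the gap generate a $t$-stable $L\{\tau\}$-submodule of infinite dimension and codimension, and $\phi$ is not simple. So in the simple case all weights are at most $(g-1)s\leq r$.

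For the last claim, $t^{-\alpha}\tau^\beta$ preserves the lattices induced by $\Lambda$ on the submodule and the quotient. Its two determinants are integral with unit product, so both are units. The first paragraph therefore applies to $M'$ and $M/M'$, and shows that they are free of finite rank over $L\{\tau\}$. The determinant of $\tau$ on each is a constant times a power of $t-T$, so each is the motive of a pure module.
\end{proof}

\subsection{Heights and valuations}
Logarithms are to base $q$. The absolute values $|\cdot|_v$ on a finite extension $L'/K$ extend the standard ones on $K$, and we write
\[\int\gamma_v=\sum_{v}\frac{[L'_v:K_v]}{[L':K]}\,\gamma_v,\]
which is unchanged on enlarging $L'$. A uniformizer $\varpi$ at a place $v$ of $L'$ contributes at least $1/[L':K]$ to $\int\log^+|\varpi^{-1}|_v$. Vectors and polynomials carry the maximum norm $\|\cdot\|_v$, and a tuple $z$ has height $h(z)=\int\log^+\|z\|_v$.

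The height of a subspace $X\subseteq\Omega^N$ with Pl\"ucker vector $\xi$ is $h(X)=\int\log\|\xi\|_v\geq0$. It is Galois invariant, it satisfies $h(X^{(1)})=qh(X)$, and it bounds the height of the reduced echelon basis of $X$. A subspace defined over $L'$ has, at each place, an orthonormal basis defined over $L'$. Such a basis remains orthonormal after extending scalars or twisting.

\begin{lemma}\label{lem:slope}
Let $X\subseteq\Omega^N$ and $Y\subseteq\Omega^{N'}$ be subspaces. Let $\lambda:X\to\Omega^{N'}/Y$ be a linear map with kernel $X'$, and with $v$-adic norm at most $q^{\gamma_v}$ for each $v$. Then
\[h(X')\leq h(X)+h(Y)+\dim(X/X')\int\gamma_v.\]
\end{lemma}

\begin{proof}
Write $\lambda(X)=Z/Y$. The product formula, applied to the determinant of $X/X'\to Z/Y$, gives $h(Z)-h(Y)\leq h(X)-h(X')+\dim(X/X')\int\gamma_v$. Now use $h(Z)\geq0$.
\end{proof}

\begin{lemma}\label{lem:angle}
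Let $Y\subseteq X$ and $X'$ be subspaces of $\Omega^N$, with $\dim Y>\dim(X\cap X')$. Suppose that $\operatorname{dist}_v(y,X')\leq q^{-\gamma_v}\|y\|_v$ for all $v$ and all $y\in Y$. Then $\int\gamma_v\leq h(X)+h(X')$.
\end{lemma}

\begin{proof}
Let $\xi_0$ and $\xi'$ be Pl\"ucker vectors of $X\cap X'$ and $X'$, and let $\zeta$ be one for a complement of $X\cap X'$ in $X$. The ratio
\[\rho_v=\frac{\|\zeta\wedge\xi'\|_v\,\|\xi_0\|_v}{\|\zeta\wedge\xi_0\|_v\,\|\xi'\|_v}\]
does not depend on the complement, and
\[\int\log\rho_v=h(X+X')+h(X\cap X')-h(X)-h(X').\]
At a given $v$, choose the complement orthogonal to $X\cap X'$. By dimension it meets $Y$, so it has an orthonormal basis containing a vector of $Y$. Thus $\rho_v\leq q^{-\gamma_v}$.
\end{proof}

From now on $\phi/L$ is weighted of type $(g,r,b)$. \emph{All implied constants depend only on $q,g,r,b$.} Choose compatible coordinates in which the tuple of coefficients of $\phi_T$ has least height, and call that height $H=h(\phi/L)$. The minimum exists because the heights lie in $\frac1d\ZZ$, and $H\geq1$ because $T$ is an eigenvalue of the differential. Set
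\[\|x\|_{w,v}=\max\{1,|x_1|_v^{q^{-w_1}},\dots,|x_g|_v^{q^{-w_g}}\},\qquad h_w(x)=\int\log\|x\|_{w,v}.\]

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item There is an $L[t]$-basis $m_1,\dots,m_r$ of $M$, consisting of monomials $X_j^{q^i}$ of degree less than $b+s$, such that each $M_k$ has basis $\{t^im_l:si+\deg m_l\leq k\}$.
\item The matrix $\Theta\in\operatorname{Mat}_r(L[t])$ with $\tau m_l=\sum_{l'}\Theta_{ll'}m_{l'}$ has degree $O(1)$ and height $O(H)$, and $\det\Theta=c(t-T)^g$ with $c\in L^*$.
\item The limit $\hat h_\phi(x)=\lim_{n\to\infty}q^{-sn}h_w(\phi_T^n(x))$ exists and is the same in all compatible coordinates. Moreover $\hat h_\phi\circ\phi_T=q^s\hat h_\phi$ and $|\hat h_\phi-h_w|\ll H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\geq b$, the dimension of $\gr_kM$ depends only on $k$ modulo $1$. Since $gs\in\ZZ$, the injection $t:\gr_kM\to\gr_{k+s}M$ is then bijective. So $\gr M$ is free over $L[t]$ on monomials of degree less than $b+s$, and there are $gs=r$ of them by a dimension count. This proves (1). For bounded $k$, the change of basis between the monomials and the $t^im_l$ in $M_k$ has height $O(H)$, by Cramer's rule. This gives (2), the determinant being the characteristic polynomial of $t$ on $M/L\tau M$ up to a constant.

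For (3), the equality $\deg(tX_j)=w_j+s$ gives $h_w(\phi_T(x))\leq q^sh_w(x)+O(H)$. Conversely, for each $j$ choose $i$ with $k=i+w_j\in[b+s,b+s+1)$. Write $X_j^{q^i}=tm+m'$, where $\deg m\leq k-s$, $\deg m'\leq k-1/g$, and the coefficients have height $O(H)$. If $\|x\|_{w,v}>1$ is attained at the index $j$, then
\[\|x\|_{w,v}^{q^k}\leq C_v\max\big\{\|\phi_T(x)\|_{w,v}^{q^{k-s}},\ \|x\|_{w,v}^{q^{k-1/g}}\big\},\]
where $C_v\geq1$ and $\int\log C_v\ll H$. Hence $q^sh_w(x)\leq h_w(\phi_T(x))+O(H)$, and the usual telescoping sum applies. A change of compatible coordinates alters $h_w$ by a bounded function.
\end{proof}

\section{Orbits and their conjugates}\label{sec:orbits}

Fix $x\in\phi(L)$. For $m\in M\otimes\Omega$, put
\[f_m=\sum_{i\geq0}m(\phi_T^i(x))\,t^{-i-1}\in\Omega((t^{-1})).\]
Then $f_{\tau m}=f_m^{(1)}$, and $f_{am}-af_m$ is a polynomial for each $a\in\Omega[t]$. Write $f_l=f_{m_l}$, and let $F$ be the column vector $(1,f_1,\dots,f_r)$. We have
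\[F^{(1)}=\Xi F,\qquad \Xi=\begin{pmatrix}1&0\\ *&\Theta\end{pmatrix}\in\operatorname{Mat}_{r+1}(L[t]),\]
and $\deg\Xi\leq c_0$ for an integer $1\leq c_0\ll1$. Set $\Xi_i=\Xi^{(i-1)}\cdots\Xi^{(1)}\Xi$, so that $F^{(i)}=\Xi_iF$, and define $\Theta_i$ likewise. Let
\[W_k=\{PF:\ P\in\Omega[t]^{r+1}\text{ a row vector with }\deg P\leq k\}.\]
Thus $W_k^{(i)}\subseteq W_{k+c_0i}$. For a series $y$, let $[y]_N\in\Omega^N$ be the vector of coefficients of $t^{-1},\dots,t^{-N}$.

\begin{lemma}\label{lem:zero}
There is an integer $c_1\ll1$ with the following property. Let $\sigma\in\Aut(\Omega/K)$, let $y\in W_k+\sigma W_k$, and let $N\geq c_1(k+1)$. If $[y]_N=0$, then $y$ is a polynomial.
\end{lemma}

\begin{proof}
Subtracting the polynomial part, we may assume that $y=O(t^{-N-1})$. The column $G=(1,f_1,\dots,f_r,\sigma f_1,\dots,\sigma f_r)$ satisfies $G^{(1)}=\Xi'G$, with $\Xi'$ built from $\Xi$ and $\sigma\Xi$. Let $\tau$ act on rows by $\tau P=P^{(1)}\Xi'$. Write $y=P_0G$ with $\deg P_0\leq k$, and put $P_i=\tau^iP_0$, so that $y^{(i)}=P_iG$. The $\Omega(t)$-span $\Nc$ of $P_0,\dots,P_{2r}$ is stable under $\tau$.

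If $(1,0,\dots,0)\in\Nc$, Cramer's rule gives an identity $a=\sum_{i\leq2r}a_iy^{(i)}$, where $a\neq0$ and the $a_i$ are polynomials of degree $O(k+1)$. This is impossible when $c_1$ is large.

Otherwise, forgetting the first coordinate embeds $\Nc$ in $(M\oplus\sigma M)\otimes\Omega(t)$. Let $\Nc_0\subseteq\Nc$ be the preimage of $(M\oplus\sigma M)\otimes\Omega$. It is stable under $t$, and it is finitely generated over $\Omega\{\tau\}$, because that ring is left Noetherian. The series $PG$ with $P\in\Nc_0$ therefore have degrees bounded above, while forming a set stable under multiplication by $t$. So they all vanish, and $y=0$.
\end{proof}

\begin{definition}
The point $x$ is \emph{$n$-regular} if
\begin{enumerate}
\item[(R1)] $PF\neq0$ for every non-zero $P\in\Omega[t]^{r+1}$ of degree at most $n$, and
\item[(R2)] $q^{sn}\hat h_\phi(x)\leq H$.
\end{enumerate}
\end{definition}

Our aim is to show that $n$-regularity forces $n\ll\log(2d)$. The arguments involve an integer parameter $e\geq1$, and every degree and truncation length in them is $O(e)$. We say that $x$ is \emph{regular at scale $e$} if it is $n$-regular for some $n\geq C_0e$, where $C_0\ll1$ is large enough to cover all of these. No other constant depends on $C_0$.

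Suppose that $x$ is regular at scale $e$, and that $k,N\ll e$. By (R1) and Lemma~\ref{lem:zero}, the $r(k+1)$ vectors $[t^if_l]_N$ with $0\leq i\leq k$ are linearly independent once $N\geq c_1(k+1)$. By (R2) and Lemma~\ref{lem:model}, the points $\phi_T^i(x)$ with $i\leq k+N$ have height $O(H)$. Hence
\begin{equation}\label{eq:heightbound}
\begin{gathered}\text{every minor of the matrix of these vectors, and every subspace}\\ \text{spanned by some of them, has height }O(e^2H).\end{gathered}
\end{equation}

We say that a matrix over $\Omega(t)$ has \emph{size} at most $k$ if it is a polynomial matrix of degree at most $k$, divided by a polynomial of degree at most $k$. Put $c_2=2r(r+1)c_0$. Call $\sigma\in\Aut(\Omega/K)$ \emph{close} if $\sigma F=BF$ for some $B$ of size at most $c_2e$. This depends only on $\sigma|_L$.

\begin{lemma}\label{lem:dichotomy}
Suppose that $x$ is regular at scale $e$, let $\sigma\in\Aut(\Omega/K)$, and let $\nu\in\{0,e\}$. Let $\iota_v\geq0$ be such that, whenever $\iota_v>0$,
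\[|\sigma z-z^{q^\nu}|_v\leq q^{-\iota_v}\quad\text{for all }z\in L\text{ with }|z|_v\leq1.\]
Then either $\sigma$ is close, or $\int\iota_v\ll e^2q^{-e}H$.
\end{lemma}

\begin{proof}
Put $k=2rc_0e$, $k'=k-c_0(e+\nu)\geq0$ and $N=c_1(k+1)$. Let $X=[W_k]_N$, $X'=\sigma X$ and $Y=[W_{k'}]_N^{(e+\nu)}$. Then $Y$ has codimension $rc_0(e+\nu)\leq k$ in $X$.

Suppose that $\iota_v>0$, and let the $y_i\in L^N$ be a $v$-orthonormal basis of $[W_{k'}]_N$. The $y_i^{(e+\nu)}$ are an orthonormal basis of $Y$, the $(\sigma y_i)^{(e)}$ lie in $X'$, and
\[\|y_i^{(e+\nu)}-(\sigma y_i)^{(e)}\|_v\leq q^{-q^e\iota_v}.\]
If $X\cap X'$ has codimension greater than $k$ in $X$, then Lemma~\ref{lem:angle} and \eqref{eq:heightbound} give $q^e\int\iota_v\leq2h(X)\ll e^2H$.

Otherwise $X\cap X'$ has codimension at most $k$ in $X'$. So for each $l$, some non-trivial combination of the $k+1$ vectors $[t^i\sigma f_l]_N$, $0\leq i\leq k$, lies in $X$. By Lemma~\ref{lem:zero}, there is a non-zero polynomial $a_l$ of degree at most $k$ with $a_l\,\sigma f_l\in W_k$. Hence $\sigma$ is close.
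\end{proof}

\begin{lemma}\label{lem:isogeny}
Suppose that $x$ is regular at scale $e$, and that $\sigma F=BF$ with $B$ of size at most $4c_2e$. Then $B$ is the only such matrix, it is invertible, and its first row is $(1,0,\dots,0)$. Its monic least common denominator lies in $\FF_q[t]$, and $\det B\in\Omega^*\cdot\FF_q(t)$.
\end{lemma}

\begin{proof}
Uniqueness and the claim about the first row follow from (R1). If $B$ were singular, there would be a relation of degree $O(e)$ among the entries of $\sigma F$, contrary to (R1). Twisting $\sigma F=BF$ and using (R1) once more gives
\[B^{(1)}\Xi=(\sigma\Xi)B.\]
The matrices $\Xi$ and $\sigma\Xi$ are invertible away from $t=T$. So the order of pole of $B$, and the order of $\det B$, are the same at $t=\alpha$ as at $t=\alpha^q$, unless $\alpha^q=T$. If $\alpha\notin\overline{\FF}_q$, then the sequence $(\alpha^{q^i})_{i\in\ZZ}$ is infinite in both directions and contains $T$ at most once, so these orders vanish. On $\overline{\FF}_q$ they are Frobenius invariant.
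\end{proof}

\section{Local estimates for derivatives}\label{sec:local}

Let $d_{\mathrm i}$ be the inseparable degree of $L/K$, and put $u=T^{1/d_{\mathrm i}}$. Then $L$ is a separable extension of $K_0=\FF_q(u)$. Let $\tilde L$ be its Galois closure. The Hasse derivatives $D_i$ with respect to $u$ act on $\tilde L$, commute with $\Gal(\tilde L/K_0)$, and satisfy $D_i(yz)=\sum_{i'}D_{i'}y\,D_{i-i'}z$. We apply them coefficientwise to series.

Derivatives have poles at the ramified places, and the ramification of $L$ may be much larger than $H$. The next lemma shows that, modulo the spaces $W_k$, these poles are small.

\begin{lemma}\label{lem:ramification}
Suppose that $x$ is regular at scale $e$. For each place $v$ of $\tilde L$ there are a number $\delta_v\geq0$ and a monic $a_v\in\FF_q[t]$, equal to $0$ and $1$ for almost all $v$, such that
\[\deg a_v\ll e,\qquad\int\delta_v\ll de^2q^{-e}H,\]
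and such that the following holds. Let $i,N\geq1$, and let $y\in L((t^{-1}))$ satisfy $D_{i'}y\in W_k$ for $0\leq i'<i$. Then there is a $z\in\tilde L((t^{-1}))$ with
\[a_v(D_iy-z)\in W_{k+O(e)}\quad\text{and}\quad\|[z]_N\|_v\leq q^{i\delta_v}\|[y]_N\|_v.\]
\end{lemma}

\begin{proof}
Let $I\subseteq\Gal(\tilde L/K_0)$ be the inertia group of $v$, and let $I_L=I\cap\Gal(\tilde L/L)$. For $\sigma\in I$, set
\[\iota_v(\sigma)=\min\{-\log|\sigma z-z|_v:z\in L,\ |z|_v\leq1\}\in(0,\infty].\]
This depends only on the embedding $\sigma|_L$, and we put $\iota_v(\sigma)=0$ for embeddings not induced by $I$. For $\lambda\geq0$, the sets $I_\lambda=\{\sigma\in I:\iota_v(\sigma)>\lambda\}$ are subgroups, decreasing from $I$ to $I_L$. Let $J$ be the largest of them in which more than half of the elements are close. Put $L'=\tilde L^J$ and $L''=\tilde L^{I_L}\supseteq L$.

\emph{The number $\delta_v$.} Let $\delta_v=-\log|\mathfrak d|_v$, where $\mathfrak d$ is the different of $L'/K_0$. At $v$, the extension $L''/\tilde L^I$ is totally ramified, and its valuation ring is generated by a uniformizer of $L$. The formula for the different of a monogenic extension, and transitivity of the different \cite[Ch.~III]{serre}, give
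\[\delta_v=\sum_{\sigma\in(I\setminus J)/I_L}\iota_v(\sigma)=\int_0^\infty\#\big((I_\lambda\setminus J)/I_L\big)\,d\lambda.\]
Whenever $I_\lambda\not\subseteq J$, at least half of $I_\lambda$ is not close. So $\delta_v\leq2\sum\iota_v(\sigma)$, the sum being over the embeddings of $L$ which are not close. There are at most $d$ of these, and Lemma~\ref{lem:dichotomy} with $\nu=0$ gives the bound on $\int\delta_v$.

\emph{The polynomial $a_v$.} Every $\sigma\in J$ is a product of two close elements, so $\sigma F=B_\sigma F$ with $B_\sigma$ of size at most $2c_2e$. By Lemma~\ref{lem:isogeny}, the denominator $a_\sigma$ of $B_\sigma$ lies in $\FF_q[t]$, and $B_{\sigma\sigma'}=\sigma(B_{\sigma'})B_\sigma$. Thus $a_{\sigma\sigma'}$ divides $a_\sigma a_{\sigma'}$. Let $a_v$ be the least common multiple of the $a_\sigma$. For a prime $\ell\in\FF_q[t]$ and $\sigma_0\in J$, average the inequality
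\[\ord_\ell a_{\sigma_0}\leq\ord_\ell a_\sigma+\ord_\ell a_{\sigma^{-1}\sigma_0}\]
over $\sigma\in J$. This shows that $\ord_\ell a_v$ is at most twice the mean of $\ord_\ell a_\sigma$, and so $\deg a_v\leq4c_2e$. In particular, the space $U=\sum_{\sigma\in J}\sigma W_k$ satisfies $a_vU\subseteq W_{k+O(e)}$.

\emph{The estimate.} If $[y]_N=0$, take $z=D_iy$. Otherwise we may assume that $\|[y]_N\|_v=1$, since for $\alpha\in L$ the series $\alpha y$ satisfies the same hypothesis, and $D_i(\alpha y)\equiv\alpha D_iy$ modulo $W_k$.

Let $(\beta_l)$ be a basis of the valuation ring of $L''$ over that of $L'$, and write $y=\sum\beta_ly_l$ with $y_l\in L'((t^{-1}))$. Each $[y_l]_N$ is integral. Using the dual basis for the trace, we see that $y_l$ is an $\tilde L$-linear combination of the $\sigma y$ with $\sigma\in J$. Hence $D_{i'}y_l\in U$ for all $i'<i$.

Let $\varpi$ be a uniformizer of $L'$ at $v$. The Hasse derivatives $D_i^\varpi$ with respect to $\varpi$ preserve the valuation ring of $L'$. By the chain rule, $D_i-(d\varpi/du)^iD_i^\varpi$ is a linear combination of the $D_{i'}$ with $i'<i$. So, modulo $U$,
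\[D_iy\equiv\sum_l\beta_lD_iy_l\equiv\Big(\frac{d\varpi}{du}\Big)^i\sum_l\beta_lD_i^\varpi y_l.\]
Take $z$ to be the right-hand side. We have $|d\varpi/du|_v=q^{\delta_v}$ at a finite place, and $|d\varpi/du|_v=q^{\delta_v}|u|_v^{-2}\leq q^{\delta_v}$ at an infinite place, so $z$ satisfies the required bound.
\end{proof}

\section{Anderson modules over global fields}\label{sec:global}

We first bound the regularity of $x$ in terms of $d$ and $H$. We then show that a sufficiently regular point forces $H$ to be bounded in terms of $d$.

\begin{proposition}\label{prop:small}
If $x$ is $n$-regular, then $n\ll\log(2dH)$.
\end{proposition}

\begin{proof}
Choose $e\ll\log(2dH)$ with $q^e\geq Cd^2e^3H$, for a large constant $C$. It suffices to show that $x$ is not regular at scale $e$, so suppose that it is.

Put $k=(c_0+c_2)e$ and $N=c_1(k+1)$. Let $\Delta$ be a non-zero maximal minor of the matrix with rows $[t^if_l]_N$, for $0\leq i\leq k$ and $1\leq l\leq r$. Call a monic irreducible $\mathfrak p\in\FF_q[T]$ of degree $e$ \emph{good} if, at every place of $L$ above $\mathfrak p$, the point $x$ and the coefficients of $\phi_T$ and $\Theta$ are integral, and $\Delta$ and $c$ are units. By \eqref{eq:heightbound} and Lemma~\ref{lem:model}, only $O(de^2H)$ primes fail to be good. There are at least $q^e/2e$ primes of degree $e$, so more than $d$ are good.

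Let $\mathfrak p$ be good, let $v$ be a place of $\Omega$ above it, and let $\sigma$ be a Frobenius element at $v$. Thus $\sigma z\equiv z^{q^e}$ for all integral $z$. For $z\in L$, this congruence holds modulo a uniformizer of the field $L\cdot\sigma L$, which has degree at most $d^2$ over $K$. So Lemma~\ref{lem:dichotomy} applies with $\nu=e$ and $\int\iota_v\geq d^{-2}$. By our choice of $e$, the element $\sigma$ is close.

Write $\sigma F=BF$. Let $a\in\FF_q[t]$ be the denominator of $B$, and let $B_1/a$ be its lower right $r\times r$ block. If $f$ is the column $(f_1,\dots,f_r)$, then
\[(B_1-a\Theta_e)f\equiv a(\sigma f-f^{(e)})\]
modulo polynomials, and the coefficients on the right vanish modulo $v$. Since $\Delta$ is a unit, it follows that $B_1$ is integral and $B_1\equiv a\Theta_e$ modulo $v$. Therefore
\[\det B_1\equiv a^r\prod_{i<e}c^{q^i}(t-T^{q^i})^g\equiv(\text{unit})\cdot a^r\,\mathfrak p(t)^g\pmod v.\]
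By Lemma~\ref{lem:isogeny}, $\det B_1$ is a constant times an element of $\FF_q[t]$. Hence $\det B\in\Omega^*\cdot\mathfrak p(t)^g$. But $B$ is determined by $\sigma|_L$, and so $\mathfrak p$ is too. As $L$ has at most $d$ embeddings over $K$, there are at most $d$ good primes, a contradiction.
\end{proof}

We now set up the Kodaira--Spencer map. Let $R=q^j$ be the least power of $q$ exceeding $gd_{\mathrm i}$, and let $\mu=R/d_{\mathrm i}$. Then $\mu$ is a power of $p$ with $g<\mu\leq qg$, and $R\ll d$. Write $L^R$ for the field of $R$th powers in $L$, which is the common kernel of $D_1,\dots,D_{R-1}$. Since $u$ is not a $p$th power in $L$, the minimal polynomial of $T$ over $L^R$ is $(t-T)^\mu=t^\mu-u^R$. Put
\[\pi=\prod_{0\leq i<j}(t-T^{q^i})^\mu\in L^R[t],\qquad\pi_1=\pi/(t-T)^\mu.\]

Let $\E=L[t]^{r+1}$, and let $\E_i\subseteq\E$ be spanned by the rows of $\Xi_i$. The characteristic polynomial of $t$ on $\E/\E_j$ is $\prod_{i<j}(t-T^{q^i})^g$. We have $\pi\E\subseteq\E_j$ and $\pi_1\E_1\subseteq\E_j$. Moreover, $\E_1$ is the preimage of $L\tau M$ under the map $(p_0,\dots,p_r)\mapsto\sum_{l\geq1}p_lm_l$.

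For $0\leq i<R$, define $\nabla_i$ on $\pi^{-1}\E_j\supseteq\E$ by
\[\nabla_i(\pi^{-1}P\,\Xi_j)=\pi^{-1}(D_iP)\,\Xi_j\qquad(P\in\E).\]
These operators satisfy the Leibniz rule. The coefficients of $\pi^{-1}\Xi_jF=\pi^{-1}F^{(j)}$ lie in $L^R$, so
\[(\nabla_iP)F=D_i(PF).\]
For $P\in\E$, the row $\pi\nabla_iP$ is a polynomial of degree at most $\deg P+O(j)$.

\begin{lemma}\label{lem:ks}
If $\nabla_iP\in\E$ for all $0\leq i<R$, then $P\in\E_1$.
\end{lemma}

\begin{proof}
The set $\Nc$ of such $P$ is an $L[t]$-module containing $\E_j$. It is stable under the $\nabla_i$, because $\nabla_i\nabla_{i'}=\binom{i+i'}{i}\nabla_{i+i'}$, and this operator is zero when $i+i'\geq R$.

The space $\pi^{-1}\E_j/\E_j$ has an $L$-basis consisting of the rows of $t^k\pi^{-1}\Xi_j$ with $k<\deg\pi$. In this basis $t$ has a matrix over $L^R$, and $\nabla_i$ acts by applying $D_i$ to coordinates. The reduced echelon basis of the stable subspace $\Nc/\E_j$ is killed by $D_1,\dots,D_{R-1}$, so this subspace is defined over $L^R$.

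Thus the characteristic polynomial of $t$ on $\Nc/\E_j$ lies in $L^R[t]$. It has $T$ as a root of multiplicity at most $g<\mu$, and so not at all. Since $t-T$ is nilpotent on $\E/\E_1$, the image of $\Nc$ there is zero.
\end{proof}

In the next two results we write
\[\eta=d^2e^2q^{-e}H+q^{c_3e},\]
where $c_3\ll1$ is sufficiently large. For $Z\subseteq M$, we write $[Z]_N\subseteq\Omega^N$ for the span of the $[f_m]_N$ with $m\in Z$.

\begin{proposition}\label{prop:growth}
Suppose that $e\geq j$ and that $x$ is regular at scale $e$. There is an $N\ll e$, which may be taken larger than any prescribed constant multiple of $e$, such that
\[q\,h([M_{k-1}]_N)\leq h([M_k]_N)+O(\eta)\qquad\text{for all }k\leq e+b+s.\]
\end{proposition}

\begin{proof}
We choose integers $k_1,k_2,N',N'',N$ in that order, each $O(e)$ and large compared with those before it. In particular, $m\mapsto[f_m]_N$ is injective on $M_k\otimes\Omega$.

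For $m=\sum p_lm_l\in M_k$, put $P_m=\pi_1\cdot(0,p_1,\dots,p_r)$ and $y_m=P_mF$. Then $y_m-\pi_1f_m$ is a polynomial. For $1\leq i\leq R$, let
\[Z_i=\{m\in M_k:\nabla_{i'}P_m\in\E\text{ for all }i'<i\}.\]
By the Leibniz rule these are $L$-subspaces, and on $Z_i$ the map $m\mapsto\nabla_iP_m\bmod\E$ is $L$-linear, with kernel $Z_{i+1}$. Clearly $Z_1=M_k$. By Lemma~\ref{lem:ks}, the inclusion $\pi_1\E_1\subseteq\E_j$, and the fact that $\pi_1(T)\neq0$, we have
\[Z_R=M_k\cap L\tau M=L\tau M_{k-1}.\]
So $h([Z_R]_N)=q\,h([M_{k-1}]_N)$, and $\dim Z_1/Z_R\leq g$. It therefore suffices to prove, for each $i<R$, that
\begin{equation}\label{eq:step}h([Z_{i+1}]_N)\leq h([Z_i]_N)+O(\eta),\end{equation}
since at most $g$ of these steps are non-trivial.

Choose $k_1$ so that, for all $m\in Z_i$, the series $\pi D_iy_m$ and the $D_{i'}y_m$ with $i'<i$ lie in $W_{k_1}$. Define
\[Y=[W_{k_2+c_0e}]_{N'}^{(-e)}.\]
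This space contains $[W_{k_2}]_{N'}$. By \eqref{eq:heightbound}, its height is only $O(e^2q^{-e}H)$. The map $m\mapsto[D_iy_m]_{N'}\bmod Y$ is $L$-linear on $Z_i$ and kills $Z_{i+1}$. Extend it to an $\Omega$-linear map
\[\lambda:[Z_i]_N\longrightarrow\Omega^{N'}/Y.\]

\emph{The kernel of $\lambda$ is $[Z_{i+1}]_N$.} An element outside $[Z_{i+1}]_N$ maps to the class of $[P'F]_{N'}$, where $P'\in\pi^{-1}\Omega[t]^{r+1}$ has size $O(e)$ and is not a polynomial. Suppose that this class is zero. Twisting $e$ times, we find a polynomial row $P''$ of degree $O(e)$ with
\[(P'^{(e)}\Xi_e-P'')F=O(t^{-N'-1}).\]
Here we have absorbed the polynomial part into the first entry of $P''$. Multiply by $\pi^{(e)}$. For $N'$ large, Lemma~\ref{lem:zero} and (R1) give $P'^{(e)}\Xi_e=P''$. But $P'^{(e)}$ has a pole at $T^{q^{e+i'}}$ for some $i'\geq0$, and $\Xi_e$ is invertible at that point. This is a contradiction.

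\emph{The norm of $\lambda$.} Fix $v$, and take $\delta_v$ and $a_v$ from Lemma~\ref{lem:ramification}. The roots of $\pi$ are transcendental over $\FF_q$, so there is an $a_v^*\in K[t]$ with $\deg a_v^*<\deg\pi$ and $a_va_v^*\equiv1\pmod\pi$. Given $m\in Z_i$, apply Lemma~\ref{lem:ramification} to $y_m$ with length $N''$. For the resulting $z$, and for $k_2$ large,
\[D_iy_m-a_va_v^*z=(1-a_va_v^*)D_iy_m+a_v^*\,a_v(D_iy_m-z)\in W_{k_2}.\]
Taking $N''\geq N'+\deg(a_va_v^*)$ for all $v$, and $N\geq N''+\deg\pi$, we obtain
\[\operatorname{dist}_v([D_iy_m]_{N'},Y)\leq\|a_v^*\|_v\,\|[z]_{N''}\|_v\leq\|a_v^*\|_v\,q^{R\delta_v}\,\|\pi_1\|_v\,\|[f_m]_N\|_v.\]
As $[Z_i]_N$ has an orthonormal basis defined over $L$, the norm of $\lambda$ is at most $q^{\gamma_v}$, where
\[\gamma_v=R\delta_v+\log\|\pi_1\|_v+\log^+\|a_v^*\|_v.\]
We have $R\int\delta_v\ll d^2e^2q^{-e}H$, and both $\pi$ and $\pi_1$ have height $O(q^j)$, which is $O(q^e)$. The polynomials $a_v\in\FF_q[t]$ have degree $O(e)$, so only $q^{O(e)}$ distinct $a_v^*$ occur, and each has height $q^{O(e)}$ by Cramer's rule. Hence $\int\gamma_v\ll\eta$, and \eqref{eq:step} follows from Lemma~\ref{lem:slope}.
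\end{proof}

\begin{proposition}\label{prop:large}
There is a constant $C\ll1$ such that, if $x$ is $n$-regular with $n\geq C\log(2d)$, then $H\leq(2d)^C$.
\end{proposition}

\begin{proof}
Suppose that $e\geq j$ and that $x$ is regular at scale $e$. Applying Proposition~\ref{prop:growth} $e$ times, and then \eqref{eq:heightbound}, we obtain
\[h([M_k]_N)\leq q^{-e}h([M_{k+e}]_N)+O(\eta)\ll\eta\qquad(k\leq b).\]
For each $k\in\frac1g\ZZ\cap[0,b]$, take the $L$-basis of $M_k$ whose image in $[M_k]_N$ is the reduced echelon basis. Select from it a basis of
\[M_k/(M_{k-1/g}+L\tau M_{k-1}),\]
and give the selected elements weight $k$. In this way we obtain $g$ elements $X_1',\dots,X_g'$ whose classes freely generate $\gr M$ over $L\{\tau\}$. They therefore form a compatible coordinate system over $L$. By construction, the values $X_l'(\phi_T^i(x))$ with $i<N$ have height $O(\eta)$.

The coefficients of $\phi_T$ in the new coordinates are those which express each $tX_l'$ in the basis of $M_{b+s}$ formed by the new monomials. By Lemma~\ref{lem:zero} and (R1), there is an $N_0\ll1$ such that $m\mapsto[f_m]_{N_0}$ is injective on $M_{b+s}\otimes\Omega$, and we may assume that $N_0<N$. Evaluating at $x,\dots,\phi_T^{N_0-1}(x)$ thus determines these coefficients by a linear system of bounded dimensions, whose entries have height $O(\eta)$. So the new model has height $O(\eta)$. By the minimality of $H$,
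\[H\ll d^2e^2q^{-e}H+q^{c_3e}.\]
Choose $e\geq j$, with $e\ll\log(2d)$, so that the first term, together with its implied constant, is at most $H/2$. Then $H\ll q^{c_3e}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Together, Propositions~\ref{prop:small} and~\ref{prop:large} give an integer $n\ll\log(2d)$ such that no point of $\phi(L)$ is $n$-regular. If (R2) fails, then $\hat h_\phi(x)>q^{-sn}H$.

If (R1) fails, then it fails for a row $P=(p_0,\dots,p_r)$ with coefficients in $L$, since $PF=0$ is a linear system over $L$. The element $m=\sum_{l\geq1}p_lm_l$ is non-zero and has $f_m=0$. So $m$ vanishes on the orbit of $x$, and its degree as a polynomial is at most $q^{sn+b+s}$. All constants in the argument are effective.
\end{proof}

\section{Torsion, and Drinfeld modules}\label{sec:torsion}

\begin{proof}[Proof of Theorem~\ref{th:torsion}]
We have $\phi(L)=\Hom_{L\{\tau\}}(M,L)$, and this functor is left exact. By Lemma~\ref{lem:weighting} and induction on the rank, we may assume that $\phi$ is simple and weighted of type $(g,r,r)$.

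Let $x$ be a torsion point. Then (R2) holds for every $n$, so the preceding proof gives a non-zero $m=\sum p_lm_l$ with $f_m=0$ and $\deg p_l\ll\log(2d)$. The set $M'=\{m'\in M:f_{m'}=0\}$ is stable under $t$ and $\tau$. Since $\phi$ is simple, the elements $m,\tau m,\dots,\tau^{r-1}m$ of $M'$ are independent over $L[t]$. Taking their determinant gives $\dim_LM/M'\ll\log(2d)$.

For an $L\{\tau\}$-module $V$ of finite dimension over $L$, the set $\Hom_{L\{\tau\}}(V,L)$ has at most $q^{\dim V}$ elements. The orbit of $x$ lies in this set for $V=M/M'$, so it has at most $(2d)^{O(1)}$ elements. In particular, the torsion submodule is killed by a single non-zero polynomial. Taking $V=M/\ell(t)M$ shows that, for each prime $\ell$, the $\ell$-torsion has dimension at most $r$ over $\FF_q[T]/(\ell)$. So $\phi^{\mathrm{Tors}}(L)$ is a sum of at most $r$ cyclic modules, each of size at most $(2d)^{O(1)}$.
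\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drinfeld}]
Here implied constants depend on $A$ and $r$. Fix a non-constant $T\in A$, and restrict $\phi$ to $\FF_q[T]$. This gives a weighted module with $g=1$ and $b=0$, with the same torsion and the same canonical height, over a field of degree $O(d)$ over $K$. Changing the field relative to which heights and degrees are normalized multiplies them by factors which can be absorbed into $\kappa$. The torsion bound is then Theorem~\ref{th:torsion}. A non-torsion orbit is Zariski dense in $\Ga$, so by Theorem~\ref{th:main} it remains to show that
\[\max\{h(j_\phi),\deg(\Disc_{\phi/L})\}\ll H.\]

Take a model $\phi_T=\sum\beta_i\tau^i$ of height $H$. If $\phi_a=\sum\alpha_k\tau^k$, then the relation $\phi_a\phi_T=\phi_T\phi_a$ gives
\[(T^{q^k}-T)\alpha_k=\sum_{1\leq i\leq k}\big(\beta_i\alpha_{k-i}^{q^i}-\alpha_{k-i}\beta_i^{q^{k-i}}\big).\]
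So, as $a$ runs over a fixed finite set of generators of $A$, the coefficients of the $\phi_a$ form a tuple $z$ of height $O(H)$. The invariant $j_\phi$ of \cite{ingram} is the weighted projective point whose coordinates are the non-linear coefficients among these, and so $h(j_\phi)\ll H$.

At a finite place $v$, the local minimal discriminant of \cite{ingram} is the least value of
\[c_v(\psi)=\frac{1}{\deg(\psi_T)-1}\log|\beta(\psi)|_v^{-1}\]
over the $v$-integral models $\psi$, where $\beta(\psi)$ is the leading coefficient of $\psi_T$ and $\deg(\psi_T)$ is its degree as a polynomial. Rescaling the coordinate by an element of $L$ of absolute value $\max\{1,\|z\|_v\}$ gives an integral model $\psi$ with $c_v(\psi)=c_v(\phi)+\log^+\|z\|_v$. Summing over the finite places, we get $\deg(\Disc_{\phi/L})\leq h(\beta(\phi))+h(z)\ll H$.
\end{proof}

\end{document}
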